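# A complete integrability criterion for Moufang foundations, and a proof of Tits' conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which Moufang foundations of 2-spherical type are the local structure of a twin building. Two necessary conditions turn out to be sufficient: the spherical rank 3 restrictions must come from buildings, and the Hua maps must be automorphisms of the foundation. This proves Tits' conjecture that integrability is decided in rank 3, with no restriction on the 2-spherical diagram or on the size of the panels. It also solves the existence problem in rank 3 itself.

## 1. Introduction

Throughout, $(W,S)$ is a Coxeter system of finite rank in which all $m_{st}$ are finite. Buildings are thick.

The *foundation* of a twin building is the union of the rank 2 residues containing a chamber. In irreducible type of rank at least 3 it is a *Moufang foundation*: a family of Moufang polygons glued along panels by isomorphisms of Moufang sets. By work of Tits and of Mühlherr and Ronan [Ti92, MR95], it determines the twin building under the following condition.

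**(co)** No rank 2 residue is the polygon of $B_2(2)$, $G_2(2)$, $G_2(3)$ or ${}^2F_4(2)$.

The classification of twin buildings therefore amounts to deciding which Moufang foundations are *integrable*, that is, come from a twin building.

Tits first conjectured that it suffices for the spherical rank 3 restrictions to be integrable [Ti92, Conjecture 2]. This was too optimistic, and he reformulated it as follows ([Ti13]; see the account in [Bi23]).

**Conjecture (Tits).** A Moufang foundation is integrable if and only if all its rank 3 restrictions are integrable.

Weiß [We14] calls this the main conjecture of the classification programme. Outside spherical type, the best previous results known to me are these.

- Mühlherr [Mü99] classified the locally split twin buildings, and the locally finite ones that satisfy (co) and have no octagon residue.
- Weiß [We14] settled the simply laced case. He also listed the candidates of type 443, without proving their existence.
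- Wendlandt [Wen] treated the exceptional twin buildings of type $\tilde C_2$.
- Bischof [Bi23] proved the conjecture when all rank 3 subdiagrams are spherical and all panels have at least 6 chambers.

Consider two conditions on a Moufang foundation $\mathcal F$, made precise in §2.3.

**(S)** Every restriction of $\mathcal F$ of type $A_3$ or $C_3$ is the foundation of a spherical building.

**(H)** Every Hua map $m(u)^{-1}m(u')$ of a panel is an automorphism of $\mathcal F$.

Condition (S) is Tits' original condition, and the foundations it allows are listed in [Ti74, TW02]. Condition (H) is the test used in [We14] to exclude foundations. It involves only automorphisms of Moufang polygons.

**Theorem A.** *A Moufang foundation of irreducible 2-spherical type and rank at least 3 is integrable if and only if it satisfies (S) and (H). In that case it is the foundation of the twin building of an RGD-system.*

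**Theorem B.** *Every Moufang foundation whose polygons are finite is integrable.*

Theorem B allows octagons and the four polygons excluded by (co).

Both (S) and (H) involve only three nodes at a time, and a reducible foundation is integrated by a direct product. Hence we obtain:

**Corollary C.** *Tits' conjecture is true.*

Combining Theorem A with the uniqueness theorem quoted above gives:

**Corollary D.** *In irreducible 2-spherical type of rank at least 3, the isomorphism classes of twin buildings satisfying (co) correspond bijectively to those of Moufang foundations satisfying (co), (S) and (H).*

Uniqueness can fail without (co) [Bi25]. We do not tabulate the solutions of (H) diagram by diagram. Section 7 illustrates the criterion by showing that all of Weiß's candidates of type 443 exist.

**Method.** The main step (§4) constructs the groups $U(x,y)$ generated by the root groups along a minimal gallery. The induction is on the distance between two rank 2 residues, one at each end of the gallery. A relation at one end can be tested on generators at the other end, and each such test takes place in a closer pair of residues. The difficult case is when exactly one wall cuts both residues. There we use a general position argument, which needs infinite root groups. Finite foundations are handled by extension of scalars.

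The use of spherical rank 3 residues in §3.1 goes back to [RT87, Ti92]. The idea in §5 of letting rank one groups act on a coset space of a colimit comes from [Ti87]; see also [Bi24].

## 2. Preliminaries

We write $g\cdot a=gag^{-1}$, and use the same notation for other actions by automorphisms. We put $U^*=U\setminus\{1\}$.

### 2.1. The Coxeter complex

Chambers are the elements of $W$, and roots are half-spaces. The root $x\alpha_s$ contains $x$ but not $xs$. The reflection of a root $\alpha$ is $r_\alpha$. Put
$$\Phi(x,y)=\{\alpha : x\in\alpha,\ y\notin\alpha\}.$$
A root $\alpha$ *cuts* a residue if the residue meets both $\alpha$ and $-\alpha$. A *cell* is a residue of rank at most 2. The chamber opposite $x$ in the cell under discussion is written $\bar x$.

For residues $R,R'$, the projection $\operatorname{proj}_RR'$ is a residue. It consists of the chambers of $R$ at minimal distance from $R'$, and it is cut exactly by the roots that cut both $R$ and $R'$.

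### 2.2. RGD-systems

An RGD-system is a group generated by nontrivial subgroups $U_\alpha$, one for each root, with the following properties.

- **(R1)** If $\alpha\ne\beta$ lie in some $\Phi(x,y)$, then $[U_\alpha,U_\beta]\le\langle U_\gamma:\gamma\in(\alpha,\beta)\rangle$. Here $(\alpha,\beta)$ consists of the other roots that lie in every $\Phi(x,y)$ containing $\alpha$ and $\beta$.
- **(R2)** For $u\in U_\alpha^*$ there are $\lambda(u),\kappa(u)\in U_{-\alpha}$ such that $m(u)=\lambda(u)u\kappa(u)$ conjugates each $U_\beta$ onto $U_{r_\alpha\beta}$.
- **(R3)** $U_{-\alpha_s}\not\le\langle U_\alpha:1\in\alpha\rangle$ for $s\in S$.

An RGD-system defines a Moufang twin building with these root groups [AB08, 8.80–8.81]. The elements $\lambda(u),\kappa(u)$ are unique and depend only on the Moufang set of $U_{\pm\alpha}$. Uniqueness and the identity $m(u)=(m(u)\cdot\kappa(u))\,\lambda(u)\,u$ show that $\lambda$ and $\kappa$ are mutually inverse maps, and that
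$$m(\lambda(u))=m(u),\qquad m(u^{-1})=m(u)^{-1},\qquad m(u)\cdot u=\lambda^3(u).$$
Write $u\sim u'$ if $u$ and $u'$ lie in the same $\lambda$-orbit.

**Lemma 2.1.** *Let $s\ne t$, $u\in U_{\alpha_s}^*$ and $v\in U_{\alpha_t}^*$. The $m_{st}$-th term of the sequence*
$$v,\quad m(v)\cdot u,\quad m(v)m(u)\cdot v,\quad m(v)m(u)m(v)\cdot u,\ \dots$$
*is $\sim u$. In particular $m(u)$ and $m(v)$ satisfy the braid relation.*

*Proof* (compare [TW02, Ch. 6]). We may assume $n=m_{st}\ge3$. Number the root groups of $\langle s,t\rangle$ cyclically modulo $2n$, with $U_1=U_{\alpha_s}$ and $U_n=U_{\alpha_t}$. There are $g_i\in U_i$ with $g_1=u$, $g_n=v$ and
$$g_n\cdot g_1=g_1g_2\cdots g_{n-1}.$$
Put $g_0=\lambda(g_n)$. Since $\kappa(g_n)\in U_0$ commutes with $g_1$, we have
$$m(g_n)\cdot g_1=g_0\cdot(g_1\cdots g_{n-1}).$$
The left side lies in $U_{n-1}^*$ and the right side in $U_1\cdots U_{n-2}\,g_{n-1}$. So both equal $g_{n-1}$, and $g_{n-1}\cdot g_0=g_0g_1\cdots g_{n-2}$. This is the original relation with indices lowered by one.

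Iterating gives elements $g_i$ with $g_{i-n}=\lambda(g_i)$. Let $[i]$ be the $\sim$-class of $g_i$ and let $m_i=m(g_i)$. Both depend only on $i$ modulo $n$, and
$$m_i\cdot[i+1]=[i-1],\qquad m_i\cdot[i]=[i].$$
Hence $c=m_{i-1}m_i$ is independent of $i$, and $c\cdot[i]=[i-2]$. As $c=m(v)m(u)$, the terms of the sequence lie in $[0],[-1],[-2],\dots$. The $n$-th lies in $[1-n]=[1]$. ∎

For a Moufang $n$-gon with infinite root groups we use the following known fact [Ab96, Lemma 18 and Proposition 7]. It is trivial for $n=2$.

**(G)** $U_1U_2\cdots U_n=\langle U_1,U_n\rangle$.

**Lemma 2.2.** *Assume the root groups are infinite and put $Q=U_1\cdots U_{n-1}$. For every cofinite subset $Z\subseteq U_n$, the groups $v\cdot U_1$ with $v\in Z$ generate $Q$.*

*Proof.* Let $M$ be the Moufang set of $\langle U_0,U_n\rangle$, and let $p_0$ be the point fixed by $U_0$. The stabiliser of $p_0$ normalises $U_1$, and $U_0$ centralises $U_1$. So $A_{gp_0}=g\cdot U_1$ defines subgroups $A_p\le Q$ for $p\in M$, and $A_p$ is centralised by the root group of $p$.

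By (G), the $U_n$-conjugates of $U_1$ generate $Q$. By transitivity, for every $p$ the groups $A_r$ with $r\ne p$ generate $Q$.

Let $F\subset M$ be finite and let $a\in A_p$. Then $a\in\langle A_r:r\in F_1\rangle$ for some finite $F_1\subset M\setminus\{p\}$. Conjugation by an element $g$ of the root group of $p$ fixes $a$ and replaces $F_1$ by $gF_1$. This root group is infinite and acts freely on $M\setminus\{p\}$, so we can arrange $gF_1\cap F=\emptyset$. Thus the $A_r$ with $r\notin F$ generate $Q$. ∎

### 2.3. Foundations

A *Moufang foundation* $\mathcal F$ consists of:

- a Moufang set $M_s$ with a base point, for each $s\in S$;
- a Moufang $m_{st}$-gon $\Delta_J$ with a chamber $c_J$, for each $J=\{s,t\}$ with $m_{st}\ge3$;
- identifications of $M_s$ and $M_t$ with the Moufang sets on the panels of $c_J$, taking base points to $c_J$.

If $m_{st}=2$, put $\Delta_J=M_s\times M_t$. The foundation is *integrable* if there are a twin building with a chamber $c$ and isomorphisms from the $(\Delta_J,c_J)$ to the pointed $J$-residues of $c$ that agree on the sets $M_s$.

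In [We14] the gluings are only required to preserve Hua maps. They are isomorphisms of Moufang sets once all rank 3 restrictions are integrable, so Corollary C covers that formulation too.

Mark a second point in each $M_s$, and an apartment of each $\Delta_J$ through the marked points. The root groups fixing the $c_J$ show that all such markings are equivalent under automorphisms of $\mathcal F$.

For $|J|\le2$ we obtain an RGD-system $G_J$, generated by the root groups of the marked apartment. Its root groups $U_{\pm\alpha_s}$ are identified with those of the two marked points of $M_s$. Under (S) we also obtain $G_K$ for every spherical $K$ of rank 3. Indeed, buildings of type $A_3$ and $C_3$ are Moufang, type $H_3$ does not occur, and for reducible $K$ we take a direct product.

For $u,u'\in U_{\alpha_s}^*$, the *Hua map* $m(u)^{-1}m(u')$ acts on each $\Delta_{\{s,t\}}$, and hence on each $M_t$. Condition (H) says that for all $t\ne r$, its actions on $M_t$ and $M_r$ are induced by an automorphism of $\Delta_{\{t,r\}}$. This automorphism can be chosen to fix the marked apartment. The condition is automatic unless $s,t,r$ are distinct and span a connected diagram.

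**In §§3–5 we assume that $\mathcal F$ has rank at least 3, satisfies (S) and (H), and has infinite root groups.**

## 3. Root groups and symmetries

### 3.1. A group for every root

Fix $e_s\in U_{\alpha_s}^*$. For spherical $J$ of rank at most 3 and $w\in W_J$, let $\dot w\in G_J$ be the product of the $m(e_s)$ along a reduced word for $w$. This is well defined by Lemma 2.1.

Let $R=x_0W_J$, with $x_0$ its shortest element. Take a copy $G_R$ of $G_J$, and index its root groups by the roots cutting $R$, via $x_0$. For $x=x_0w\in R$ define the chart
$$c_x^R:G_J\to G_R,\qquad g\mapsto\dot w\cdot g .$$
It maps the root group of $\beta$ to that of $x\beta$. For $P\subset R$, identify the root groups of $G_P$ with the corresponding ones of $G_R$ by means of $c^R_x(c^P_x)^{-1}$, where $x\in P$. Since $w\mapsto\dot w$ is multiplicative when lengths add, this is independent of $x$ and is transitive in chains of residues.

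The spherical residues of ranks 1, 2 and 3 cut by $\alpha$ index the vertices, edges and 2-cells of the wall of $\alpha$ in the Davis complex. This wall is the fixed set of an isometry of a CAT(0) space [Da08], so it is simply connected. The identifications therefore produce a single group $U_\alpha$, which is the root group of $\alpha$ in every $G_R$ with $R$ cut by $\alpha$.

The identifications respect $\lambda$, $\kappa$ and the commutator relations. For $x,y$ in a cell $R$ put
$$U_R(x,y)=\langle U_\alpha:\alpha\in\Phi(x,y)\rangle\le G_R .$$

**Lemma 3.1.** *Let $R,R'$ be rank 2 cells cut by the same roots. If $x,y\in R$ and $x',y'\in R'$ satisfy $\Phi(x,y)=\Phi(x',y')$, then the identity on root groups extends to an isomorphism $U_R(x,y)\cong U_{R'}(x',y')$.*

*Proof.* Use induction on $d(R,R')$, the case $R=R'$ being trivial. Choose $p\in R$ and $q\in R'$ at minimal distance. Let $s$ be a left descent of $p^{-1}q$, and let $J$ be the type of $R$. Every element of $J\cup\{s\}$ is a left descent of $p^{-1}\bar q$, so $T=pW_{J\cup\{s\}}$ is spherical of rank 3.

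The cell $R_1=\operatorname{proj}_TR'$ is cut by the same roots as $R$ and is closer to $R'$. The assertion holds for $R$ and $R_1$, because both groups are the same subgroup of $G_T$. ∎

### 3.2. Symmetries

Let $\mathcal F_x$ be the family of groups $U_{\pm x\alpha_s}$, $s\in S$. An *isomorphism* $\varphi:\mathcal F_x\to\mathcal F_y$ is a family of isomorphisms $U_{\pm x\alpha_s}\to U_{\pm y\alpha_s}$ that extends, for each rank 2 cell $R\ni x$, to an isomorphism of RGD-systems $\varphi_R:G_R\to G_{yx^{-1}R}$. The charts give isomorphisms $c_x:\mathcal F=\mathcal F_1\to\mathcal F_x$.

A *symmetry over* $g\in W$ is a family of isomorphisms $U_\alpha\to U_{g\alpha}$, one for each root, that extends to an isomorphism $G_R\to G_{gR}$ for every rank 2 cell $R$.

**Proposition 3.2.** *Every isomorphism $\mathcal F_x\to\mathcal F_y$ extends to a symmetry. For each $u\in U_\alpha^*$ there is a symmetry $\mu(u)$ over $r_\alpha$ that acts on $G_R$ as conjugation by $m(u)$, for every rank 2 cell $R$ cut by $\alpha$.*

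*Proof.* For $u\in U_{\pm x\alpha_s}^*$ define $\tau_x(u):\mathcal F_x\to\mathcal F_{xs}$ on $U_{\pm x\alpha_t}$ as conjugation by $m(u)$ in $G_{xW_{\{s,t\}}}$. It depends only on the $\sim$-class of $u$, and $\tau_x(u)^{-1}=\tau_{xs}(u^{-1})$.

If $\ell(xs)>\ell(x)$, then $\tau_x(c_xe_s)=c_{xs}c_x^{-1}$. Changing $u$ changes $\tau_x(u)$ by a Hua map. So by (H), every $\tau_x(u)$ is an isomorphism.

For an isomorphism $\varphi:\mathcal F_x\to\mathcal F_y$ put
$$\varphi^s=\tau_y(\varphi u)\,\varphi\,\tau_x(u)^{-1}:\mathcal F_{xs}\to\mathcal F_{ys}.$$
Then $(\varphi^s)_R=\varphi_R$ for each rank 2 cell $R$ containing $x$ and $xs$. Hence $\varphi^s$ is independent of $u$, and $(\varphi^s)^s=\varphi$. The operation respects composition. Define $\varphi^f$ for words $f$ in $S$ by iteration.

Fix a cell $R$ of type $\{s,t\}$ and put $n=m_{st}$. Let $f=tst\cdots$ have $n-1$ letters. For $x\in R$, the chambers $x$ and $xf$ lie on the two panels of $R$ cut by $x\alpha_s$. We claim that
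$$\tau_x(u)^f=\tau_{xf}(u)\qquad(u\in U_{x\alpha_s}^*).\tag{3.1}$$

Choose $v\in U_{x\alpha_t}^*$. Let $\sigma(u,v):\mathcal F_x\to\mathcal F_{\bar x}$ be the composite of the maps $\tau$ along the gallery of type $sts\cdots$, with successive arguments $u,\ m(u)\cdot v,\ m(u)m(v)\cdot u,\dots$. Define $\sigma(v,u)$ in the same way along $tst\cdots$, and let $\sigma'$ be the composite of its first $n-1$ steps.

The definition of $\varphi^f$ gives $\sigma(u,v)=\tau_x(u)^f\sigma'$. Lemma 2.1 gives $\sigma(v,u)=\tau_{xf}(u)\sigma'$. So for any $v$, equation (3.1) for $(x,s,u)$ is equivalent to
$$\sigma(u,v)=\sigma(v,u).\tag{3.2}$$
Symmetrically, (3.2) is equivalent to (3.1) for $(x,t,v)$. Thus if (3.2) holds at $x$ for one pair $(u,v)$, it holds at $x$ for all pairs.

At the shortest chamber $x$ of $R$, it holds for $(c_xe_s,c_xe_t)$, since both sides equal $c_{\bar x}c_x^{-1}$. Taking inverses passes from (3.1) for $(x,s)$ to (3.1) for $(xs,s)$. Hence (3.1) and (3.2) hold throughout $R$.

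For any $\varphi$ defined on $\mathcal F_x$, equation (3.2) now gives
$$\varphi^{sts\cdots}=\sigma(\varphi u,\varphi v)\,\varphi\,\sigma(u,v)^{-1}=\varphi^{tst\cdots},$$
with $n$ letters on each side. So $\varphi^w$ is well defined for $w\in W$. Since walls are connected, these maps form a symmetry.

Finally, write $\alpha=x\alpha_s$ and let $\mu(u)$ extend $\tau_x(u)$. By (3.1) and connectedness of the wall, $\mu(u)$ restricts to $\tau_z(u)$ at every chamber $z\in\alpha$ adjacent to the wall. ∎

## 4. The groups $U(x,y)$

A *marked group* on a set $\Psi$ of roots is a group together with homomorphisms from the $U_\alpha$, $\alpha\in\Psi$, whose images generate it. We identify marked groups that are isomorphic compatibly with these maps. The *restriction* to a subset of $\Psi$ is the subgroup generated by the corresponding images. Symmetries act on marked groups by transport of structure.

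A *system* on a pair of cells $(R,R')$ assigns to each $(x,y)\in R\times R'$ a marked group $U(x,y)$ on $\Phi(x,y)$, subject to two axioms.

- **(A)** Suppose $(x_1,y_1)\in R\times R'$ arises from $(x,y)$ by replacing one chamber with an adjacent one, and $\Phi(x,y)=\Phi(x_1,y_1)\sqcup\{\alpha\}$. Then $U(x,y)=U(x_1,y_1)\rtimes U_\alpha$.
- **(B)** Let $p=\operatorname{proj}_Ry$ and $q=\operatorname{proj}_{R'}x$. The restrictions of $U(x,y)$ to $\Phi(x,p)$ and $\Phi(q,y)$ are $U_R(x,p)$ and $U_{R'}(q,y)$.

A system restricts to a system on each subpair. Call a pair *thin* if at least one of its cells has rank at most 1, and *small* if both do.

**Lemma 4.1.** *In a system, with $p=\operatorname{proj}_Ry$, the group $U(x,y)$ is a restriction of $U(\bar p,y)$, and*
$$U(x,y)=U(p,y)\rtimes U_R(x,p).\tag{4.1}$$
*The symmetric statements hold in the second variable. A system on $(R,R')$ is determined by its restrictions to the small subpairs at distance $d(R,R')$.*

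*Proof.* The chamber $x$ lies on a minimal gallery from $\bar p$ to $p$, so the first claim follows from (A).

By (A), the root groups $U_R(p_1,p)$, for $p_1\in R$ adjacent to $p$, normalise $U(p,y)$. By (G) they generate $U_R(\bar p,p)$. Together with the unique factorisation obtained by iterating (A), this proves (4.1).

It also shows that all $U(x,y)$ with $x\in R$ are determined by the systems on the pairs $(\pi,\{y\})$, where $\pi\subseteq R$ has rank at most 1 and contains $p$. Each such $(\pi,R')$ has distance $d(R,R')$. Apply the same argument to these pairs in the second variable. ∎

**Theorem 4.2.** *There are systems on all pairs of cells that are compatible with restriction and invariant under symmetries.*

We use induction on $D=d(R,R')$. Assume that compatible invariant systems are given on all pairs at distance less than $D$. Call these pairs *old*.

### Step 1. Thin pairs

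Suppose $D=0$. If one cell contains the other, use the groups $U_T(x,y)$ of the larger cell $T$. Otherwise $R\cap R'$ is a single chamber $z$, and we put
$$U(x,y)=U_R(x,z)\times U_{R'}(z,y).\tag{4.2}$$
These definitions agree on small subpairs at distance 0, because $U_{-z\alpha_s}$ and $U_{z\alpha_t}$ commute in a polygon for $s\ne t$. By Lemma 4.1 they are compatible.

Suppose $D>0$, and choose $(x,y)\in R\times R'$ at distance $D$. For a left descent $s$ of $x^{-1}y$, let $R_s$ be the residue obtained by adding $s$ to the type of $R$. For a right descent $t$, define $R'_t$ likewise. As the pair is thin, one of $(R_s,R')$ and $(R,R'_t)$ is an old pair of cells containing it.

We claim that all old pairs containing $(R,R')$ induce the same system on it. By Lemma 4.1 we may assume that $(R,R')$ is small. An old pair containing it contains some $(R_s,R')$ or some $(R,R'_t)$. For every $s$ and $t$, these two old pairs lie in the old pair $(R_s,R'_t)$. The claim follows from compatibility of the old systems.

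Give $(R,R')$ this common system. Compatibility and invariance are immediate.

### The action along a wall

Put $L_\alpha=U_\alpha*U_{-\alpha}$, and let $\tilde m(u)=\lambda(u)u\kappa(u)\in L_\alpha$ for $u\in U_{\pm\alpha}^*$.

Let $\{x,x'\}$ and $\{y,y'\}$ be panels at distance at most $D$, both cut by $\alpha$, with $x,y\in\alpha$. By (A), we have $U(x,y)=U(x',y')$. This group is normalised by $U_\alpha$ in $U(x,y')$ and by $U_{-\alpha}$ in $U(x',y)$. So $L_\alpha$ acts on it.

**Lemma 4.3.** *The element $\tilde m(u)$ acts on $U(x,y)$ as $\mu(u)$ does.*

*Proof.* Use induction on $d(x,y)$. If $x=y$, the group is trivial. Otherwise there is a rank 2 cell $T\supset\{x,x'\}$ that is closer to $\{y,y'\}$. The projection of $\{y,y'\}$ to $T$ is the other panel $\{x_1,x_1'\}$ of $T$ cut by $\alpha$, say with $x_1\in\alpha$.

By (4.1), the group $U(x,y)$ is generated by the $L_\alpha$-invariant subgroups $U(x_1,y)$ and $U_T(x,x_1)$. The claim holds on the first by induction. It holds on the second by (B) and Proposition 3.2. ∎

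### Step 2. Two cells of rank 2

Such a pair is maximal. By Lemma 4.1, it suffices to construct a system that agrees with Step 1 on the small subpairs at distance $D$. It is then unique, hence invariant, and it agrees with Step 1 on all thin subpairs at distance $D$.

Let $P=\operatorname{proj}_RR'$ and $P'=\operatorname{proj}_{R'}R$. Until the new system is defined, every group $U(\cdot,\cdot)$ below is taken from a thin subpair at distance $D$.

**Case 1: $P=R$ and $P'=R'$.** Take $U(x,y)$ from the thin pair $(R,\{y\})$. Axiom (A) and the first half of (B) hold because they hold on $(R,\pi)$ for each panel $\pi\subset R'$. Since $\Phi(x,p)=\Phi(q,y)$, the second half of (B) follows from Lemma 3.1. Every small subpair lies in some $(R,\pi)$, so the required agreement holds.

**Case 2: $P=\{x\}$ and $P'=\{y\}$.** Put
$$U=U(x,y),\quad Q=U_R(\bar x,x),\quad Q'=U_{R'}(y,\bar y),\quad E=U(\bar x,y)=U\rtimes Q.$$
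Let $x_1,x_2$ be the neighbours of $x$ in $R$, and $y_1,y_2$ those of $y$ in $R'$.

The root group $B_j=U_{R'}(y,y_j)$ acts on $E$, because $U(\bar x,y_j)=E\rtimes B_j$. It acts trivially on $E/U$, because $E$ and $U(x,y_j)$ are normal in $U(\bar x,y_j)$ and intersect in $U$.

Thus $B_1*B_2$ acts on $E$ and preserves each $U(x_i,y)$. On this subgroup the action factors through $Q'$, since $U(x_i,\bar y)=U(x_i,y)\rtimes Q'$. By (G), the two subgroups $U(x_i,y)$ generate $E$, and $B_1*B_2\to Q'$ is onto. So $Q'$ acts on $E$.

Put $V=E\rtimes Q'$. Then $V/U=Q\times Q'$. Define the new system by restriction from $V$. Its group at $(a,b)$ is the preimage of $U_R(a,x)\times U_{R'}(y,b)$, which gives (A) and (B). By construction it agrees with Step 1 on the pairs $(R,\{y,y_j\})$, and these contain all small subpairs at distance $D$.

**Case 3: $P=\{x,x'\}$ and $P'=\{y,y'\}$ are panels.** Both are cut by a root $\alpha$, say with $x,y\in\alpha$. Let $x^*\ne x'$ be the other neighbour of $x$ in $R$, and $y^*\ne y'$ the other neighbour of $y$ in $R'$. Write $\bar x'$ and $\bar y'$ for the chambers opposite $x'$ and $y'$. Put $L=L_\alpha$ and
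$$U=U(x,y),\qquad Q=U_R(\bar x',x),\qquad Q'=U_{R'}(y,\bar y'),$$
$$A=U_R(x^*,x),\qquad B=U_{R'}(y,y^*),\qquad E=U(\bar x',y)=U\rtimes Q.$$
The root group $A\le Q$ is centralised by $U_\alpha$, and $B\le Q'$ is centralised by $U_{-\alpha}$. The group $L$ acts on $Q'$ inside $G_{R'}$. It acts on $E$ because $U(\bar x',y')=E\rtimes U_\alpha$ and $U(\bar x,y)=E\rtimes U_{-\alpha}$.

Step 1 supplies the following information.

1. By Lemma 4.3 and Proposition 3.2, $\tilde m(u)$ acts on $E$ and $Q'$ as $\mu(u)$ does. By invariance, $\tilde m(u)g\tilde m(u)^{-1}$ acts as $\mu(u)(g)$ does, for $g\in U_{\pm\alpha}$.

2. The group $U(\bar x',y^*)=E\rtimes B$ gives an action $\psi:B\to\operatorname{Aut}E$. As in Case 2, it is trivial on $E/U$. It commutes with $U_{-\alpha}$, since $B$ and $U_{-\alpha}$ commute in $U(x',y^*)\le U(\bar x,y^*)$ by (B).

3. If $h$ is a product of two elements $\tilde m(u)$, then $h\psi(b)h^{-1}=\psi(h\cdot b)$. Indeed, $h$ acts as a symmetry over $1$, and this symmetry is an automorphism of $E\rtimes B$.

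4. The group $U(x^*,\bar y)=UA\rtimes(Q'\rtimes U_\alpha)$ gives a $U_\alpha$-equivariant action $\rho:Q'\to\operatorname{Aut}(UA)$. For $b\in B$ we have $\rho(b)=\psi(b)|_{UA}$.

We shall extend $\psi$ to an $L$-equivariant action of $Q'$ on $E$. Call $g\in L$ *good* if
$$g\psi(b)g^{-1}|_{UA}=\rho(g\cdot b)\qquad\text{for all }b\in B.$$
This depends only on the actions of $g$ on $E$ and $Q'$. Elements of $U_\alpha$ are good by (4). By (2) and (3), goodness is preserved under right multiplication by elements of $U_{-\alpha}$ and by products of two elements $\tilde m(u)$.

*Claim: for each $u\in U_\alpha$, the element $vu$ is good for all but at most one $v\in U_{-\alpha}$.*

This is clear if $u=1$. Otherwise assume $v_1=v\lambda(u)^{-1}\ne1$. Then
$$vu=v_1\tilde m(u)\kappa(u)^{-1}\in U_\alpha\,\tilde m(v_1)\,U_\alpha\,\tilde m(u)\,U_{-\alpha}.$$
By (1), this element acts like an element of $U_\alpha\,\tilde m(v_1)\tilde m(u)\,U_{-\alpha}$. So it is good, proving the claim.

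Let $\Gamma\le\operatorname{Aut}E\times Q'$ be generated by the pairs $(u\psi(b)u^{-1},\,u\cdot b)$ with $u\in U_\alpha$ and $b\in B$. By (G), it projects onto $Q'$. By the claim, every $(\theta,q)\in\Gamma$ satisfies
$$v\theta v^{-1}|_{UA}=\rho(v\cdot q)\quad\text{for all but finitely many }v\in U_{-\alpha}.\tag{4.3}$$
By Lemma 2.2, any cofinite family of the groups $v^{-1}\cdot(UA)$ generates $E$. So for each $q$, at most one $\theta\in\operatorname{Aut}E$ satisfies (4.3).

Hence $\Gamma$ is the graph of an action of $Q'$ on $E$ that extends $\psi$ and is trivial on $E/U$. It is $U_\alpha$-equivariant by construction. It is $U_{-\alpha}$-equivariant because condition (4.3) is invariant under $U_{-\alpha}$.

Thus $L$ acts on $V=E\rtimes Q'$, and $V/U=Q\times Q'$. Define the new system by restriction from $V\rtimes L$. Axiom (B) is clear.

To check (A), let $Q_a$ be the product of the root groups in $Q$ whose roots contain $a\in R$. Let $Q'_b$ be the product of those in $Q'$ whose roots do not contain $b\in R'$. The new group at $(a,b)$ contains $U$. Its quotient by $U$ is $Q_a\times Q'_b$ if the wall of $\alpha$ does not separate $a$ from $b$. Otherwise the quotient is $(Q_a\times Q'_b)\rtimes U_{\pm\alpha}$, with the sign chosen so that $a\in\pm\alpha$. So (A) follows from the corresponding decompositions in $G_R$ and $G_{R'}$.

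Finally, a small subpair at distance $D$ contains $(x,y)$ or $(x',y')$. If it contains $(x,y)$, its groups are restrictions of $E\rtimes U_\alpha$ or of $E\rtimes(U_{-\alpha}\times B)$, both in Step 1 and in the new system. So the two systems agree there. By (1), the new system is invariant under $\mu(u)$, which interchanges $(x,y)$ and $(x',y')$. Hence they also agree on the subpairs containing $(x',y')$.

This proves Theorem 4.2. ∎

We now have one marked group $U(x,y)$ for each pair of chambers. Axiom (A), equations (4.1) and (4.2), and Lemma 4.3 hold throughout $W$. Moreover $U(x,y)=U_R(x,y)$ when $x,y$ lie in a cell $R$.

## 5. The twin building

Let $U_x$ be the colimit of the groups $U(x,y)$, $y\in W$, along the inclusions for adjacent $y$. Since roots are gallery connected, $U_x$ is a marked group on the roots containing $x$. Put
$$\Omega_x=\bigsqcup_{y\in W}U_x/U(x,y),$$
where $U(x,y)$ stands for its image in $U_x$. Write $[y]$ for the trivial coset in the component $y$. A symmetry over $g$ induces bijections $\Omega_x\to\Omega_{gx}$. Our aim is to identify all the sets $\Omega_x$.

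**Lemma 5.1.** *The groups $U_{x\alpha_s}$, $s\in S$, generate $U_x$.*

*Proof.* Suppose $d(x,y)\ge2$. Let $R'$ be the rank 2 cell containing the last three chambers of a minimal gallery from $x$ to $y$, and let $q=\operatorname{proj}_{R'}x$. By Lemma 4.1 and (G), the group $U(x,y)$ lies in the group generated by the $U(x,q_1)$, with $q_1\in R'$ adjacent to $q$. Since $d(x,q_1)<d(x,y)$, induction applies. ∎

**Lemma 5.2.** *Let $x,x'$ be adjacent, with $\Phi(x,x')=\{\alpha\}$. There is a unique bijection $T=T_{x,x'}:\Omega_x\to\Omega_{x'}$ that commutes with $U_\beta$ for all $\beta\supset\{x,x'\}$ and satisfies*
$$T[y]=[y]\quad(y\in W),\qquad T(u[y])=\lambda(u)^{-1}[r_\alpha y]\quad(y\in\alpha,\ u\in U_\alpha^*).$$
*These bijections are compatible with symmetries, and $T_{x',x}=T^{-1}$. For $u\in U_\alpha^*$ we have*
$$\mu(u)=\lambda(u)\,T\,u\,T^{-1}\,\kappa(u)\,T\quad\text{as maps }\Omega_x\to\Omega_{x'}.\tag{5.1}$$

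*Proof.* By (A), killing all root groups other than $U_\alpha$ gives a decomposition $U_x=N\rtimes U_\alpha$. Similarly $U_{x'}=N'\rtimes U_{-\alpha}$. By Lemma 5.1, both $N$ and $N'$ are generated by the $U_\beta$ such that $\beta$ contains $\{x,x'\}$ and cuts a rank 2 cell through this panel. Call these the *nearby* root groups.

Put
$$Y=\operatorname*{colim}_{y\in\alpha}U(x,y),\qquad Y'=\operatorname*{colim}_{y\notin\alpha}U(x',y).$$
By (A), $U_{-\alpha}$ acts on $Y$ and $U_\alpha$ acts on $Y'$. Let $C$ be the free product of the groups $U(x,y)=U(x',y')$ over all panels $\{y,y'\}$ cut by $\alpha$, with $y\in\alpha$. Then $L_\alpha$ acts on $C$. The natural maps $i:C\to Y$ and $i':C\to Y'$ are equivariant for $U_{-\alpha}$ and $U_\alpha$ respectively. By Lemma 4.3,
$$\mu(u)\circ i=i'\circ\tilde m(u).$$

The group $U_x$ is the pushout of $Y\leftarrow C\to Y'\rtimes U_\alpha$. It follows that $N$ is the colimit of the star-shaped diagram with centre $C$ and arms
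$$i':C\to Y',\qquad i\circ u^{-1}:C\to Y\quad(u\in U_\alpha),$$
where the arm $u$ maps to $N$ by $a\mapsto uau^{-1}$. Indeed, $U_\alpha$ acts on this colimit, and the semidirect product has the same presentation as the pushout. Likewise $N'$ is the colimit with arms $i$ and $i'\circ v^{-1}$, $v\in U_{-\alpha}$.

These two diagrams are isomorphic. Both contain the arms $i$ and $i'$. For $u\ne1$, match the arm $u$ with the arm $v=\lambda(u)^{-1}$ by the isomorphism $f_u=\mu(u)\circ\kappa(u)^{-1}:Y\to Y'$. This is legitimate because
$$f_u\circ i\circ u^{-1}=i'\circ\tilde m(u)\kappa(u)^{-1}u^{-1}=i'\circ v^{-1}.$$
We obtain an isomorphism $N\to N'$ that is the identity on the images of $Y$ and $Y'$, and hence on each $U_\beta$ with $\beta\supset\{x,x'\}$. For $y\in\alpha$ it maps $u\cdot U(x,y)$ onto $v\cdot U(x',r_\alpha y)$.

The points $[y]$ for $y\in W$, together with the points $u[y]$ for $y\in\alpha$ and $u\ne1$, represent the $N$-orbits in $\Omega_x$ without repetition. Their prescribed images represent the $N'$-orbits in $\Omega_{x'}$ in the same way. We have just seen that the stabilisers correspond. So $T$ exists and is unique. Uniqueness gives compatibility with symmetries. Together with $\lambda(\lambda(u)^{-1})^{-1}=u$, it also gives $T_{x',x}=T^{-1}$.

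To prove (5.1), identify the two sets by $T$. For $y\in\alpha$, the formula for $T$ shows that $U_\alpha[y]\cup\{[r_\alpha y]\}$, with its actions of $U_{\pm\alpha}$, is a copy of the Moufang set of $\alpha$. The permutations $\mu(u)$ and $\tilde m(u)$ therefore agree on it. These subsets meet every $N$-orbit.

By Proposition 3.2, the two permutations also conjugate the nearby root groups in the same way. These groups generate $N$, so the permutations are equal. ∎

**Lemma 5.3.** *The composite of the maps $T$ around a rank 2 cell $R$ is the identity.*

*Proof.* Fix a direction around $R$, and let $h_x$ be the resulting permutation of $\Omega_x$, for $x\in R$. It fixes every $[y]$ and commutes with $U_\beta$ whenever $\beta\supset R$. Let $\Pi_x$ be the group generated by the conjugates of $h_x$ under $U_R(x,\bar x)$.

We first show that $T_{x,x'}$ carries $\Pi_x$ to $\Pi_{x'}$ for adjacent $x,x'\in R$. Let $\Phi(x,x')=\{\alpha\}$. Use the maps $T$ to identify all $\Omega_z$ with $z\in R\cap\alpha$, and separately all those with $z\in R\setminus\alpha$. Then $U_\alpha$ acts on the first set, $U_{-\alpha}$ acts on the second, and $\mu(u)$ is a well-defined map from the first to the second.

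The two panels of $R$ cut by $\alpha$ give two bijections between these sets. Identify the sets by $T_{x,x'}$. The other bijection becomes $h=h_x^{\pm1}$. Applying (5.1) at both panels gives
$$\lambda(u)u\kappa(u)=\lambda(u)\,huh^{-1}\,\kappa(u)\,h,$$
and therefore
$$u^{-1}h^{-1}u=h^{-1}\,\kappa(u)h\kappa(u)^{-1}.$$
So the $U_\alpha$-conjugates and the $U_{-\alpha}$-conjugates of $h$ generate the same group. Now $U_R(x,\bar x)=QU_\alpha$ and $U_R(x',\bar x')=QU_{-\alpha}$ for a common subgroup $Q$ that commutes with $T_{x,x'}$. Hence $\Pi_x$ corresponds to $\Pi_{x'}$.

Let $z\in R$. In $\Omega_{\bar z}$, the group $U_R(\bar z,z)$ fixes $[y]$ whenever $\operatorname{proj}_Ry=z$. By (4.2), it centralises $U_{z\alpha_r}$ for each $r$ outside the type of $R$. So $\Pi_{\bar z}$ has both properties, and the maps $T$ transfer them to every $\Pi_x$.

Letting $z$ vary, we see that $\Pi_x$ fixes all $[y]$ and centralises the $U_{x\alpha_r}$ with $r$ outside the type of $R$. It is also normalised by $U_R(x,\bar x)$. By Lemma 5.1 it is normalised by $U_x$. Hence it fixes every point of $\Omega_x$. ∎

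The maps $T$ therefore identify all $\Omega_x$ with one set $\Omega$. Since roots are gallery connected, each $U_\alpha$ has a well-defined action on $\Omega$. Let $G\le\operatorname{Sym}\Omega$ be the group that these actions generate.

**Proposition 5.4.** *$(G,(U_\alpha))$ is an RGD-system, and its twin building has foundation $\mathcal F$.*

*Proof.* The group $U_x$ acts freely on the orbit of $[x]$, so it embeds in $G$.

Each $U(x,y)$ embeds too, by induction on $d(x,y)$. Write $U(x,y)=U(x',y)\rtimes U_\alpha$ with $x'$ adjacent to $x$. The retraction $U_x\to U_\alpha$ shows that the kernel of $U(x,y)\to G$ lies in $U(x',y)$, which embeds by induction.

*(R2).* The symmetry $\mu(u)$ acts on $\Omega$ and conjugates $U_\beta$ onto $U_{r_\alpha\beta}$. By (5.1) it equals $\lambda(u)u\kappa(u)$.

*(R3).* The group $\langle U_\alpha:1\in\alpha\rangle$ preserves each component of $\Omega_1$. A nontrivial element of $U_{-\alpha_s}$ has the form $\lambda(u)^{-1}$, and it maps $[s]$ to $u[1]$. So the two groups intersect trivially.

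*(R1).* Let $g$ be a commutator of elements of $U_\alpha$ and $U_\beta$. Consider minimal galleries from $x\in\alpha\cap\beta$ to $y\in(-\alpha)\cap(-\beta)$. By (A), $g$ has a unique factorisation into root elements in the order of such a gallery. Its $\alpha$- and $\beta$-factors are trivial, by (A) applied to the subgallery that begins and ends by crossing these two walls.

Fix one such pair $(x_0,y_0)$ and put $\Psi=\Phi(x_0,y_0)$. Consider the property that all nontrivial factors of $g$ belong to roots in $\Psi$. It is unaffected by extending or shortening the gallery by one step, as long as the endpoints stay in the two given sets.

The property is also unaffected by a braid move in a rank 2 cell. Indeed, the crossed roots of that cell which lie in $\Psi$ are consecutive, so their root groups have the same product in either order.

The two sets of endpoints are gallery connected, so the property is independent of the gallery. It holds for galleries from $x_0$ to $y_0$, and hence always. As $(x_0,y_0)$ was arbitrary, all nontrivial factors belong to $(\alpha,\beta)$.

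Finally, the rank 2 residues at the fundamental chamber have the same root group sequences as the polygons of $\mathcal F$. An isomorphism of root group sequences induces an isomorphism of polygons with marked apartments [TW02, Ch. 7]. These isomorphisms agree on each $M_s$, since they preserve the marked points and commute with $U_{\alpha_s}$. ∎

## 6. Finite foundations and the proof of Theorem A

### Proof of Theorem B

We may assume that the diagram is connected and has rank at least 3. The finite Moufang polygons are those of
$$A_2(q),\quad B_2(q),\quad {}^2A_3(q),\quad {}^2A_4(q),\quad G_2(q),\quad {}^3D_4(q),\quad {}^2F_4(q);$$
see [TW02, Ch. 34]. Each panel is a projective line, a Hermitian Moufang set or a Suzuki Moufang set over a finite field $E$. In the standard coordinates on its root group, the *diagonal automorphisms* are, respectively,
$$a\mapsto ca,\qquad (a,b)\mapsto(ca,c\bar cb),\qquad (a,b)\mapsto(ca,c^{1+\vartheta}b)\qquad(c\in E^*),$$
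where $\vartheta$ is the Tits automorphism. We use two standard facts [St68].

- **(F1)** An isomorphism between two of these Moufang sets that preserves the marked points preserves the type, and is a field isomorphism followed by a diagonal automorphism. This follows from the description of the automorphisms of $\mathrm{PSL}_2$, $\mathrm{PSU}_3$ and $\mathrm{Sz}$. In the four solvable cases, the normalisers in the symmetric group are $S_3$, $S_4$, $\mathrm{AGL}_2(3)$ and $\mathrm{AGL}_1(5)$, which give the same answer.
- **(F2)** Hua maps act on the panels by diagonal automorphisms. Every pair of diagonal automorphisms of the two panels is induced by an element of the adjoint torus. This also holds over infinite algebraic extensions.

All fields involved have the same characteristic $p$. Choose a prime $l>3$ dividing none of their degrees, and put $k=\bigcup_n\mathbb F_{p^{l^n}}$. Replace each field $E$ by the infinite field $E\otimes_{\mathbb F_p}k$.

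The twisting automorphisms of order 2 and 3 extend trivially on $k$. Tits automorphisms extend uniquely, because $l$ is odd. By (F1) the gluings extend. We obtain a Moufang foundation $\mathcal F^k$ with infinite root groups. The group $\operatorname{Gal}(k/\mathbb F_p)$ acts on it, and the fixed points in its root group sequences are the root group sequences of $\mathcal F$.

The gluings preserve diagonal automorphisms, so $\mathcal F^k$ satisfies (H) by (F2).

For (S), a restriction of type $A_3$ or $C_3$ consists of a projective plane glued along a projective line to a plane or a quadrangle. Each possible choice of this second polygon and panel occurs in a building of type $A_3$, $B_3$, $C_3$, ${}^2D_4$, ${}^2A_5$ or ${}^2A_6$. The choice of gluing is immaterial, since every element of $\mathrm{P\Gamma L}_2$ extends to the plane. So (S) holds. The same arguments show that $\mathcal F$ itself satisfies (H) and (S).

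Let $G$ be the RGD-system that Proposition 5.4 gives for $\mathcal F^k$. By Proposition 3.2, the Galois automorphisms extend to symmetries over $1$. These act on $\Omega$ and normalise $G$ and each $U_\alpha$. Let $U_\alpha^0$ be the subgroup of $U_\alpha$ fixed by all of them.

If $u$ is fixed, so are $\lambda(u)$ and $\kappa(u)$. This gives (R2) for the groups $U^0_\alpha$, and shows that they are all nontrivial. The unique factorisation in the proof of Proposition 5.4 gives (R1). The trivial intersection proved there gives (R3).

So the $U_\alpha^0$ generate an RGD-system. Its rank 2 root group sequences and their gluings are those of $\mathcal F$, so its twin building has foundation $\mathcal F$. ∎

### Proof of Theorem A

By the classification of Moufang polygons [TW02], a Moufang polygon with one finite root group is finite. Since the diagram is connected, the root groups of $\mathcal F$ are either all finite or all infinite.

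In the finite case we have just shown that (S), (H) and integrability all hold.

In the infinite case, sufficiency is Proposition 5.4. Conversely, suppose $\mathcal F$ is the foundation of a twin building. Its spherical rank 3 residues give (S). The twin building satisfies (co), so it is Moufang [AB08, Theorem 8.27], and its root groups restrict to those of the polygons. Each $m(u)^{-1}m(u')$ is then an automorphism of the twin building fixing the fundamental chamber. This gives (H). ∎

## 7. Example: type 443

The theorem "Classification of 443 Twin Buildings" in [We14] lists seven families (i)–(vii) of candidate foundations. Each has quadrangles on $\{1,2\}$ and $\{2,3\}$ and a triangle on $\{1,3\}$.

**Corollary 7.1.** *Every foundation in these seven families is integrable.*

*Proof.* The listed gluings are isomorphisms of Moufang sets, and (S) is vacuous. We check (H), using the commutator relations and Hua maps given in [We14]. Write $U_1,U_2,U_3$ for the simple root groups and $h_i$ for the Hua maps at node $i$.

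In (iv)–(vii), both quadrangles are of quadratic form type. In such a quadrangle, any scalar on the field together with any similitude of the quadratic space defines an automorphism. The maps $h_1$ and $h_3$ act on the opposite quadrangle in this way. The maps $h_2$ act on $U_1$ and $U_3$ by central scalars, which define an automorphism of the triangle.

In (i)–(iii), the quadrangles are two copies of one unitary quadrangle over a skew field $K$, with $U_1=U_3=K$. The maps $h_1(s)$ and $h_3(s)$ agree on $U_2$, and $h_3(s)$ acts on $U_3$ by $v\mapsto svs$. Every right multiplication on $U_3$, together with the identity on $U_2$, defines an automorphism of the quadrangle. So for $h_1(s)$ it suffices to check that it acts on $U_3$ as $v\mapsto svc$ for some $c$.

In (ii), $K$ is commutative and all Hua maps act on $U_1$ and $U_3$ by scalars, so (H) holds.

In (i) and (iii), $K$ is a quaternion algebra with norm $N$, and the commutator map of the triangle is $(v_1,v_3)\mapsto\bar v_1v_3$. Thus $h_1(s)$ acts on $U_3$ by $v\mapsto\bar s^{-1}v=svN(s)^{-1}$, as required. The case of $h_3$ is symmetric. Finally, $h_2$ acts by $(v_1,v_3)\mapsto(cv_1,cv_3)$ for some $c\in K^*$. This multiplies the commutator map by $N(c)$, so it defines an automorphism of the triangle. ∎
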